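# Dynamic Connectivity in Optimal Space at Every Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Man, Gill, Bender, Dhulipala and Tench recently showed that connectivity in a fully dynamic graph with $V$ vertices and $E$ edges can be maintained in $O(\min\{V+E,\ V\log V\log(2+E/V)\})$ words with amortized update time $O(\log^4V)$. We improve both bounds and prove that the new space bound is optimal. For every $E\ge V$, the space complexity of dynamic connectivity with high success probability is
$$\Theta\!\left(V\log V\cdot\log\Big(1+\frac{E}{V\log V}\Big)\right)\text{ words.}$$
The lower bound needs only yes/no connectivity queries. The upper bound is a reduction that brings any linear-space connectivity structure down to this space and adds only $O(\log V)$ to the order of its operation time. With the Cluster Forest algorithm, the amortized expected update time is $O(\log^2V/\log\log V)$.

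## 1 Introduction

A dynamic connectivity structure reports whether two vertices are connected while edges are inserted and deleted. *Lossless* structures store every edge. The Cluster Forest algorithm [22] uses $O(V+E)$ words and $O(\log^2V/\log\log V)$ amortized time per update. *Sketch-based* structures, which build on [2, 13], use $O(V\log^2V)$ words at any density, but their update time is $O(\log^4V)$ [8, 21].

De Man et al. [5] combined the two by sketching only the edges between high-degree vertices. Their main theorem gives space $O(\min\{V+E,\ V\log V\log(2+E/V)\})$, amortized update time $O(\log^4V)$, and query time $O(\log V/\log\log V)$. It leaves the following open.

> **Question.** How much space does dynamic connectivity need at a given density? Must a structure that attains this space be slower than a lossless one?

**Technical Insights.** We sketch a hierarchy of random edge samples and use it to maintain a sparse subgraph with the right components. There are three obstacles.

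1. Optimal space allows only $O(\log V)$ words per vertex for each sample, so only cuts with $O(\log V)$ edges can be decoded. Two components of a sample may be joined by many more edges. We therefore place $O(\log V)$ intermediate graphs between consecutive samples and decode small cuts in all of them.
2. An update cannot afford to visit all these graphs. We work in phases during which the sketched graph only loses edges. Only $O(V)$ edges of each sample ever cross its tracked cuts during a phase, and these edges pay for nearly all the work.
3. Lower bounds for spanning forests extract edges from the algorithm's output, but a connectivity query names no edge. We show that an algorithm which knows the component of a vertex must nevertheless be able to guess some of its neighbors.

### 1.1 Our Contributions

Write
$$\Phi(V,E)=V+V\log V\cdot\log\Big(1+\frac{E}{V\log V}\Big).$$

**Theorem 1 (Space-Optimal Dynamic Connectivity).** *Dynamic connectivity can be maintained in $O(\Phi(V,E))$ words w.h.p., where $E$ is the current number of edges. Updates take amortized expected time $O(\log^2V/\log\log V)$, and queries take worst-case time $O(\log V/\log\log V)$.*

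The update time improves on [5] by a factor of $\log^2V\log\log V$. The space is never asymptotically larger, and it is smaller just above $E=V\log V$. At $E=V\log V\log\log V$, for example, it falls from $V\log V\log\log V$ to $V\log V\log\log\log V$. Theorem 1 is an instance of a general reduction.

**Theorem 2 (Reduction to Lossless Connectivity).** *Let ALG be a deterministic or Las Vegas dynamic connectivity structure with linear space, amortized expected update time $t_u$, and query time $t_q$. Then dynamic connectivity can be maintained in $O(\Phi(V,E))$ words w.h.p., with amortized expected update time $O(t_u+t_q+\log V)$ and query time $O(t_q)$.*

Since $t_u+t_q=\Omega(\log V)$ [17], going from linear space to space $O(\Phi)$ costs only a constant factor in time per operation. The space cannot be reduced further, whatever the running time.

**Theorem 3 (Space Lower Bound).** *Let $V\le E\le\binom V2$. Suppose a randomized structure answers each connectivity query correctly with probability at least $1-V^{-1/2}$ on every fixed sequence of $O(E)$ or $O(V^2)$ operations whose graph never has more than $E$ edges. Then it uses $\Omega(\Phi(V,E)\log V)$ bits.*

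**Earlier Work.** Nelson and Yu [16] proved that reporting a *spanning forest* needs $\Omega(V\log^3V)$ bits when the density is unrestricted. Chao et al. [4] determined the dependence of that problem on the error probability and the number of deletions. For deciding connectivity, Yu [23] proved a tight bound for distributed sketches and left the streaming case open. The best earlier space bound we know for that case is $\Omega(V\log V)$ bits [19].

Our algorithm uses Thorup's sampling hierarchy for decremental connectivity [20] and the sampling argument of Karger, Klein and Tarjan [14]. The idea of removing small cuts between rounds of sampling is due to Aamand et al. [1]. Those algorithms store the whole graph. Our contribution is to run such a process from sketches of optimal size with logarithmic overhead.

Our lower bound borrows the two-coloring of neighbors from [23] and the interleaving of random and forced removals from [12]. It also uses the fixing of heavy sets [10] and the notion of a spread family [3].

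## 2 Preliminaries

### 2.1 Model

We use a word RAM with $\Theta(\log V)$-bit words. The graph is simple and initially empty. The operation sequence has polynomial length, is fixed in advance, inserts only absent edges, and deletes only present ones.

*With high probability* (w.h.p.) means with probability $1-V^{-c}$ for any desired constant $c$. In Theorems 1 and 2, w.h.p. all answers are correct and the space bound holds at all times. Expected times are conditioned on this event, and initialization takes $O(V\log V)$ time.

On $n$ vertices and at most $m$ edges, ALG is assumed to use $O(n+m)$ words and $O(n\log n)$ initialization time. Wulff-Nilsen's deterministic structure [22] qualifies, with $t_u=O(\log^2V/\log\log V)$ and worst-case $t_q=O(\log V/\log\log V)$. Hence Theorem 2 implies Theorem 1. To store a multigraph in ALG, we ignore loops and keep multiplicities in a balanced search tree.

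An edge **crosses** a graph $H$ if its endpoints lie in different components of $H$. For an edge set $U$ and a vertex set $C$, let $\partial_UC$ be the set of edges of $U$ with exactly one endpoint in $C$.

### 2.2 Sketching Primitives

The next two lemmas adapt standard constructions and are proved in Appendix A.

**Lemma 4 (Cut Sketches).** *Let $k=\Theta(\log V)$. An edge set $U$ has linear sketches of $O(k)$ words per vertex that can be updated in $O(k)$ time per edge. Over polynomially many uses, w.h.p. the sum of the sketches in a set $C$ has the following properties.*

1. *It is zero exactly when $\partial_UC=\emptyset$.*
2. *It determines in $O(k^2)$ time whether $|\partial_UC|\le2k$. If so, it lists $\partial_UC$ in expected time $O(k^2)$ per edge.*

*The sets $U$ and $C$ may depend on earlier outputs.*

**Lemma 5 (Hashing).** *Let $m=O(V\log V)$. There is a random function from vertex pairs to any polynomial-size range that takes $O(V\log V)$ words and $O(\log V)$ evaluation time. It is $r$-wise independent for an $r=\Theta(\log V)$ with any desired constant. No adaptive procedure making at most $m$ evaluations distinguishes it from a truly random function with advantage more than $V^{-c}$.*

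**Invertible Bloom Lookup Tables.** An IBLT [9] of capacity $m$ has $O(m)$ cells and uses a constant number $j\ge3$ of random hash functions. It supports insertions and deletions. Whenever it holds at most $m$ keys, it lists them with $O(m)$ cell operations, except with probability $O(m^{2-j})$. We take $m=\Theta(V\log V)$ and use the hash functions of Lemma 5.

## 3 Space-Optimal Fully-Dynamic Connectivity

This section gives the algorithm of Theorem 2. Let $\ell=\lceil c'\ln V\rceil$ for a large constant $c'$, and let $k=3\ell$.

### 3.1 Algorithm Structure

**Phases.** At the start of a phase, let $L\ge0$ be the least integer with $E\le2^LVk$. The phase lasts $\Delta$ updates, where $\Delta=\lceil(V+E)/8\rceil$ if $L=0$ and $\Delta=\lceil VkL/8\rceil$ otherwise. Throughout the phase $\Phi(V,E)=\Theta(\Delta)$, and $L$ changes by at most one between phases.

If $L=0$, we put the whole graph in a fresh copy of ALG. Assume from now on that $L\ge1$. Edges inserted during the phase are **new** and are stored explicitly. The other edges are **old**. They form a graph $G_0$ that only loses edges.

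**Levels.** Draw independent functions $h_0,\dots,h_{L+1}$ with range $[2\ell]$ from Lemma 5, and put
$$G_{a+1}=\{e\in G_a:h_a(e)\le\ell\}.$$
We store $G_L$ explicitly. For each $a\le L$ we also store a set $K_a\subseteq G_a$ of **recovered** edges, with the invariant
$$K_a\text{ contains every edge of }G_a\text{ that crosses }G_{a+1}.\tag{1}$$
For $a<L$ we keep vertex sketches of $U_a=G_a\setminus K_a$ and an IBLT of $G_a$.

By (1) and induction, $G_L\cup K_{L-1}\cup\dots\cup K_0$ has the same components as $G_0$. One copy of ALG holds these edges and the new edges. It answers all queries.

**Stages.** For $a<L$ and $0\le i\le\ell$, define the stage graph
$$G_{a,i}=G_{a+2}\cup\{e\in G_a:h_a(e)\le i\}.$$
These graphs form a chain:
$$G_{L+1}=G_{L-1,0}\subseteq\dots\subseteq G_{L-1,\ell}=G_{L-2,0}\subseteq\dots\subseteq G_{0,\ell}=G_1.\tag{2}$$
Let $B_a$ be the set of edges that, at some moment of the phase, belong to $G_a$ and cross $G_{a+2}$.

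**Lemma 6.** *W.h.p., the following hold for every phase and every $a<L$.*

1. *$|G_L|=O(Vk)$ and $|B_a|\le8V$.*
2. *At any moment, let $U\subseteq G_a$ be such that every component $C$ of every $G_{a,i}$ has $|\partial_UC|=0$ or $|\partial_UC|>k$. Then no edge of $U$ crosses $G_{a+1}$.*

To maintain (1), it therefore suffices to recover the cut of a stage component whenever that cut is small.

### 3.2 Processing Updates

**Components.** For each stage we store the member list of every component and the component name of every vertex. A copy of ALG holds $G_{L+1}$.

For $i\ge1$, another copy holds a multigraph $H_{a,i}$. Its nodes are the components of $G_{a,i-1}$, and its edges are the $e\in K_{a+1}$ with $h_a(e)=i$. Each vertex keeps a list of its incident edges in $H_{a,i}$. An edge enters this multigraph as soon as it is recovered.

If (1) holds for $K_{a+1}$, the components of $H_{a,i}$ are those of $G_{a,i}$. Indeed, an edge of $G_a$ with $h_a(e)=i$ lies in $G_{a+1}$. If it is not in $K_{a+1}$, its endpoints are already connected in $G_{a+2}$.

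**Cuts.** A component $C$ of $G_{a,i}$ is **active** if $\partial_{U_a}C\ne\emptyset$. Only active components store a sketch. Each also stores a counter, initially zero. Level $a$ has a queue of active components and three procedures.

- **Remove$(e)$** takes $e$ out of $U_a$. Subtract $e$ from its two vertex sketches. If $e$ crosses $G_{a,0}$, then at every stage that it crosses, subtract it from the two component sketches and increment their counters. Deactivate and dequeue any component whose sketch becomes zero. Queue any active component whose counter reaches $k$.
- **Settle** empties the queue. For each queued component, test whether its cut has at most $2k$ edges. If so, add these edges to $K_a$ and Remove them. Otherwise, reset its counter.
- **Split** handles a component $C$ of $G_{a,i}$ that breaks into $C'$ and $C''$, with $|C'|\le|C''|$. Rename the vertices of $C'$. If $i<\ell$, move their edges in $H_{a,i+1}$ to a new node. If $i=0$, compute the sketch of $C'$ by summing vertex sketches. If $i\ge1$, sum the sketches of the *active stage-0 components* inside $C'$. Obtain the sketch of $C''$ by subtraction. If exactly one side is active, it has the same cut as $C$ and inherits its counter. If both are active, queue both. Then Settle.

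An active component outside the queue had more than $2k$ cut edges when its cut was last tested, and has since lost fewer than $k$. So once level $a$ has correct components and an empty queue, Lemma 6 gives (1) for $K_a$.

**Deletion Algorithm.** An old edge $e=\{u,v\}$ is deleted in two steps.

1. Delete $e$ from every explicit set, IBLT and copy of ALG that contains it. At each level with $e\in U_a$, call Remove$(e)$ and Settle.
2. Walk up the chain (2), starting at the first graph that contained $e$. At each graph, query its copy of ALG to see whether $u$ and $v$ are still connected. If they are, stop. Otherwise, find the side with fewer vertices and call Split.

When $G_{L+1}$ splits, we also scan the edges of $G_L$ at the smaller side and add the crossing ones to $K_L$. A split of $G_{a,\ell}=G_{a-1,0}$ is applied first at level $a$ and then at level $a-1$.

The walk reaches level $a$ only when (1) holds for $K_{a+1}$, so its queries are answered correctly. It may stop at the first positive answer because the graphs are nested.

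**Changing Phases.** At the end of a phase, add each $K_a$ with $a<L$ back into the vertex sketches. Insert the new edges into the sketches, the IBLTs and $G_L$, according to their hash values. If $L$ increases, draw the missing hash functions and sketch the explicit sample. If $L$ decreases, recover $G_{L-1}$ from its IBLT and discard the sketches and hash functions that are no longer needed.

Then rebuild the copies of ALG and the stages, in the order (2), beginning with $K_L$. At each stage, compute the components from scratch, compute their sketches by the sums used in Split, queue the active ones, and Settle.

**Analysis.** The next lemma completes the proof of Theorem 2. Lemmas 6 and 7 are proved in Appendix B.

**Lemma 7.** *A phase, including its setup, uses $O(\Delta)$ words, $O(\Delta)$ updates and queries to ALG, and $O(\Delta\log V)$ further expected time.*

## 4 A Matching Space Lower Bound

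We now prove Theorem 3 for a structure with $S$ bits of memory and large $V$. This also covers space bounds that hold w.h.p., since we may stop the structure when it exceeds its bound.

Fix a large integer constant $\kappa_0\ge e^4$ and a small constant $\varepsilon\le0.01$. Suppose first that $E<\kappa_0V$. Join each of $\lfloor V/2\rfloor$ vertices to one of $\lfloor V^{1/4}\rfloor$ hubs at random. Queries recover each choice with probability $1-o(1)$, so Fano's inequality gives $S=\Omega(V\log V)$, as required.

Otherwise, set $n=\lfloor V/2\rfloor$, $N=\lfloor\sqrt n\rfloor$, and
$$d=\lfloor\min\{E/V,\,N^{0.01}\}\rfloor,\quad \lambda=\min\{d/\kappa_0,\,\varepsilon\ln N\},\quad \kappa=d/\lambda,\quad \Lambda=\tfrac14\ln\kappa.$$
Then $\lambda,\Lambda\ge1$ and $n\lambda\Lambda=\Omega(\Phi(V,E))$. It suffices to show that $S>n\lambda\Lambda\ln N$.

### 4.1 The Hard Input

The vertices are $n$ **rows**, $d$ **blocks** of $N$ **columns** each, and two hubs named $0$ and $1$. Choose $X\in[N]^{n\times d}$ uniformly. For each entry $(u,j)$, insert an edge from row $u$ to column $(j,X_{u,j})$. Let $M$ be the resulting memory state. Independently, choose:

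- a uniform set $A\subseteq[d]$ of **live** blocks;
- a uniform coloring $P$ of the columns by $\{0,1\}$;
- for each row $u$, a type $\rho_u=(\sigma_u,q_u,Q_u)$.

Here $\sigma_u$ is a uniform color. With probability $1/2$ the rate $q_u$ is $1$, and otherwise it is $e^{-\theta}$ with $\theta$ uniform in $[2\Lambda,3\Lambda]$. The set $Q_u$ contains each block independently with probability $q_u$.

Entry $(u,j)$ **survives** if $j\in A\cap Q_u$ and $P(j,X_{u,j})=\sigma_u$. Delete the edges of all other entries in lexicographic order. Join each column of a live block to the hub of its color. Finally, query each row against hub $1$.

The graph never has more than $E$ edges. The correct answer for a row $u$ with a surviving entry is $\sigma_u$. By averaging, fix the structure's random bits so that the expected fraction of wrong answers is at most $V^{-1/2}$.

**Transcripts.** The transcript $T$ consists of $M$, $A$, the colors in live blocks, and the matrix $X$ with surviving entries replaced by "?". It determines the structure's answers.

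For a set $R$ of columns, $T\ominus R$ consists of $R$ and a copy of $T$ with further erasures. Within live blocks, the colors of columns in $R$ and the entries pointing to $R$ are also replaced by "?". From now on, $R$ contains each column independently with probability $\eta=N^{-0.3}$.

**Information About One Row.** For a row $v$, let $\chi=(P(j,X_{v,j}))_{j\in[d]}$. Let $Z$ be the other rows of $X$, with "?" in each entry that would survive if all blocks were live. Put
$$\Gamma=(A,P,\rho_{-v},\chi,Z),\qquad F=(\Gamma,M),\qquad Y=X_{v,A},\qquad \xi=(\xi_j)_{j\notin A},$$
where $\xi_j=(X_{u,j})_{u\in[n]}$ lists all entries of block $j$. Mutual information is measured in nats. An expression such as $\Pr[Y\mid F]$ denotes a conditional probability evaluated at the realized values.

**Lemma 8.** *There are a row $v$ and a function $g$ such that*

1. *$\Pr[\text{row }v\text{ has a surviving entry and }g(T\ominus R,\sigma_{-v})\ne\sigma_v]\le3N^{-0.28}$;*
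2. *$I(Y;M\mid\Gamma,\xi)\le12S/n$.*

### 4.2 Two Worlds

Fix this row $v$. World $0$ uses the coloring $P^0=P$. World $1$ uses the coloring $P^1$ obtained by flipping column $(j,X_{v,j})$ for every $j\notin A$. Let $F^b$ be $F$ computed from $P^b$. Both worlds have the original distribution, and they share $M$, $Y$ and $\xi$.

Give each block an independent exponential clock $\tau_j$ of rate $1$, and let
$$J(\theta)=\{j\notin A:\ P^0(j,X_{v,j})=0,\ \tau_j>\theta\}.$$
The entries of row $v$ in $J(\theta)$ have color $b$ in world $b$. For either $b$, the set $J(\theta)$ is determined by $F^b$ and the clocks.

Let $J\subseteq\bar A=[d]\setminus A$. Call a nonempty $W\subseteq J$ **heavy for $J$ in world $b$** if
$$\Pr[X_{v,W}\mid F^b,Y,\xi_{\bar A\setminus J}]>N^{-0.4|W|},$$
where $J$ and $W$ are treated as fixed. Call $J$ **light** if it has no heavy subset in either world. Let $\theta$ be uniform in $[2\Lambda,3\Lambda]$.

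**Lemma 9 (Correctness Makes Light Sets Rare).** *The probability that $J(\theta)$ is nonempty and light is at most $N^{-0.06}$.*

**Lemma 10 (Small Space Makes Light Sets Common).** *There is an absolute constant $C$ such that, if $\varepsilon$ is small enough and $S\le n\lambda\Lambda\ln N$, then $J(\theta)$ is light with probability at least $e^{-C\lambda}$.*

Lemmas 8–10 are proved in Appendix C.

*Proof of Theorem 3.* Given $\theta$, each block lies in $J(\theta)$ independently with probability at least $\kappa^{-3/4}/4$. Hence
$$\Pr[J(\theta)=\emptyset]\le\exp(-\lambda\kappa^{1/4}/4)\le\tfrac12e^{-C\lambda}$$
when $\kappa_0$ is large. If $S\le n\lambda\Lambda\ln N$, Lemmas 9 and 10 give
$$N^{-0.06}\ge\tfrac12e^{-C\lambda}\ge\tfrac12N^{-C\varepsilon}.$$
This is false for small $\varepsilon$. ∎

## 5 Conclusion

Dynamic connectivity needs $\Theta(\Phi(V,E))$ words at every density $E\ge V$, and this space can be reached at the speed of any linear-space lossless structure.

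Two questions about time remain. Our update bound is amortized, and we do not obtain a worst-case version. We also do not reach the $O(\log V(\log\log V)^2)$ update time of Huang et al. [11] in optimal space, because their theorem does not state a linear space bound. By Theorem 2, any linear-space implementation of their structure would suffice.

## References

1. A. Aamand, A. Karczmarz, J. Łącki, N. Parotsidis, P. M. R. Rasmussen, M. Thorup. Optimal decremental connectivity in non-sparse graphs. ICALP 2023. arXiv:2111.09376.
2. K. J. Ahn, S. Guha, A. McGregor. Analyzing graph structure via linear measurements. SODA 2012.
3. R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. *Ann. of Math.*, 2021.
4. Z. Chao, J. Cen, H. Ma, H. Wang. Space-optimal algorithms for spanning forests in dynamic streams at every confidence level: with and without deletion constraints. arXiv:2611.04365, 2026.
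5. Q. De Man, G. Gill, M. A. Bender, L. Dhulipala, D. Tench. Hybrid sketching methods for dynamic connectivity on sparse graphs. arXiv:2605.15173, 2026.
6. M. Dietzfelbinger, F. Meyer auf der Heide. A new universal class of hash functions and dynamic hashing in real time. ICALP 1990.
7. S. Even, Y. Shiloach. An on-line edge-deletion problem. *J. ACM*, 1981.
8. D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv:1509.06464, 2015.
9. M. T. Goodrich, M. Mitzenmacher. Invertible Bloom lookup tables. Allerton 2011.
10. M. Göös, S. Lovett, R. Meka, T. Watson, D. Zuckerman. Rectangles are nonnegative juntas. STOC 2015.
11. S.-E. Huang, D. Huang, T. Kopelowitz, S. Pettie, M. Thorup. Fully dynamic connectivity in $O(\log n(\log\log n)^2)$ amortized expected time. *TheoretiCS*, 2023.
12. M. Kapralov, J. Nelson, J. Pachocki, Z. Wang, D. P. Woodruff, M. Yahyazadeh. Optimal lower bounds for universal relation, and for samplers and finding duplicates in streams. FOCS 2017.
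13. B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
14. D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM*, 1995.
15. Y. Minsky, A. Trachtenberg, R. Zippel. Set reconciliation with nearly optimal communication complexity. *IEEE Trans. Inf. Theory*, 2003.
16. J. Nelson, H. Yu. Optimal lower bounds for distributed and streaming spanning forest computation. SODA 2019.
17. M. Pătraşcu, E. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM J. Comput.*, 2006.
18. M. O. Rabin. Probabilistic algorithms in finite fields. *SIAM J. Comput.*, 1980.
19. X. Sun, D. P. Woodruff. Tight bounds for graph problems in insertion streams. APPROX/RANDOM 2015.
20. M. Thorup. Decremental dynamic connectivity. *J. Algorithms*, 1999.
21. Z. Wang. An improved randomized data structure for dynamic graph connectivity. arXiv:1510.04590, 2015.
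22. C. Wulff-Nilsen. Faster deterministic fully-dynamic graph connectivity. SODA 2013.
23. H. Yu. Tight distributed sketching lower bound for connectivity. SODA 2021.

## A Sketching Primitive Proofs

We work in $\mathbb F_p$, where the prime $p$ is a sufficiently large polynomial in $V$.

*Proof of Lemma 4.* We combine cut cancellation [2, 13] with algebraic set recovery as in [15]. Identify edges with elements of $\{1,\dots,V^2\}$. Give each edge $e$ the sign $s_v(e)=1$ at one endpoint and $-1$ at the other. Define
$$f_C(z)=\sum_{v\in C}\ \sum_{e\in U,\ e\ni v}\frac{s_v(e)}{z-e}.$$
Internal edges cancel, so the poles of $f_C$ are exactly $\partial_UC$. The sketch consists of the coefficients of $z^{-1},\dots,z^{-4k}$, which are signed power sums, and the value $f_C(z_0)$. Here $z_0$ is a random field element outside $\{1,\dots,V^2\}$.

Two proper rational functions with denominators of degree at most $2k$ are equal if these $4k$ coefficients agree. The Berlekamp–Massey algorithm finds such a function in lowest terms in $O(k^2)$ time, if one exists. We accept it if its value at $z_0$ is correct. Its $x\le2k$ poles are then found in expected time $O(x^2\log p)$ [18].

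A wrong candidate, including the zero function, passes with probability $O(V^2/p)$. An execution with exact tests is independent of $z_0$. A union bound over its tests shows that the real execution agrees with it w.h.p. ∎

*Proof of Lemma 5.* We use two-level hashing in the style of [6]. Let $\phi$ be $r$-wise independent with range $[V]$, and let $f_1,\dots,f_V$ be independent $r$-wise independent functions. Put $h(e)=f_{\phi(e)}(e)$. All are random polynomials over $\mathbb F_p$ reduced to their ranges. This reduction causes a bias of $V^{O(1)}/p$, which is negligible.

Fix $\phi$. A sequence of evaluations and answers with at most $r$ keys in each bucket has the same probability as under a truly random function. In a run with a truly random function, the evaluated keys are independent of $\phi$. Some bucket then overflows with probability at most $V(em/(Vr))^r$. This is polynomially small for a large $r=\Theta(\log V)$. ∎

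## B Dynamic Connectivity Proofs

*Proof of Lemma 6.* The phases and the values of $L$ depend only on the input. By a union bound, it suffices to treat one phase, level and moment.

*Part 1.* The initial size of $G_L$ is a sum of $r$-wise independent indicators with mean $\mu=O(Vk)$. Counting $r$-subsets gives $\Pr[|G_L|\ge x]\le(e\mu/x)^r$ for integers $x\ge r$. This proves the first bound.

Condition on the initial $G_a$, and suppose for now that $h_a$ and $h_{a+1}$ are truly random. List the edges of $G_a$ in reverse order of deletion, with undeleted edges first. Grow a forest along this list. If the endpoints of the next edge $e$ lie in different trees, *probe* $h_a(e)$ and $h_{a+1}(e)$, and add $e$ to the forest if $e\in G_{a+2}$.

The forest always spans the listed edges of $G_{a+2}$. While an edge is present, so are all edges listed before it. Hence every edge of $B_a$ is probed. Each probe succeeds with probability $1/4$, and at most $V-1$ succeed. So there are at most $8V$ probes, except with probability $e^{-\Omega(V)}$.

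*Part 2.* Put $W_{-1}=G_a$. To obtain $W_i$ from $W_{i-1}$, first discard the edges that do not cross $G_{a,i}$. Then repeatedly discard the cut of any component of $G_{a,i}$ with between $1$ and $k$ remaining cut edges.

By induction, $W_i$ contains every edge of $U$ that crosses $G_{a,i}$. Indeed, a discarded cut of a component $C$ has at most $k$ edges and contains $\partial_UC$, so $\partial_UC$ is empty. It remains to show that $W_\ell=\emptyset$.

Let $n_i$ count the components of $G_{a,i}$ touched by $W_i$. Condition on $G_{a,0},\dots,G_{a,i}$. Each edge of $W_i$ enters $G_{a,i+1}$ independently, with probability at least
$$\frac{1/(4\ell)}{3/4}=\frac1k.$$
A touched component has more than $k$ such edges. It therefore merges with another touched component with probability at least $1-1/e$. Thus
$$\mathbb E\,n_{i+1}\le\tfrac12(1+1/e)\,\mathbb E\,n_i,\qquad\text{and so}\qquad\Pr[W_\ell\ne\emptyset]\le V\cdot0.7^{\ell}.$$

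*Hashing.* The probes of Part 1 determine the components of every $G_{a,i}$ at every moment, and hence every $W_i$. Both bad events can thus be recognized with $O(V)$ adaptive evaluations. Applying Lemma 5 to $h_a$ and $h_{a+1}$ in turn transfers the bounds to the actual functions. ∎

*Proof of Lemma 7.* The case $L=0$ is immediate apart from the change of $L$, which is treated last. Fix a level $a<L$. Every edge ever in $K_a$ lies in $B_a$, and every edge ever in $K_L$ lies in $B_{L-1}$. So each of these sets receives $O(V)$ edges.

Let $w(C)$ count the endpoints of $B_a$-edges in $C$. The total weight is at most $16V$. Stage $0$ is settled whenever sketches are computed at a stage $i\ge1$. At those times every active stage-0 component has weight more than $k$. An active component at stage $i\ge1$ contains one when it is created, so it too has weight more than $k$.

*Space.* The hash functions, IBLT, vertex sketches and stage-0 sketches take $O(Vk)$ words. Every later stage has $O(V/k)$ active components, so its sketches take $O(V)$ words. Its lists and its copy of ALG also take $O(V)$ words. The level thus uses $O(Vk)$ words.

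*Tests.* Stage $0$ has at most $2V$ components over the phase. At a later stage, the components of weight more than $k$ form a forest under inclusion with $O(V/k)$ leaves. Only roots and children of branching nodes are queued at creation, which gives $O(V/k)$ tests.

Counters are incremented at most $16V$ times per stage, which causes $O(V/k)$ further tests per stage. In total the level makes $O(V)$ tests and lists $O(V)$ edges, in expected time $O(Vk^2)$.

*Removals.* Removing an edge of $B_a$ costs $O(k\ell)$, for a total of $O(Vk^2)$. Any other removal costs $O(k)$ and is charged to its deletion.

*Splits.* At a stage $i\ge1$, search from $u$ and $v$ in alternation [7], following the member lists of stage $i-1$ and the edges of $H_{a,i}$. Stop when one search finishes. If it found the side with more vertices, scan the old member list to get the other side. The time is linear in the number of vertices and $H_{a,i}$-edge endpoints in the smaller side $C'$.

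Computing the sketches costs $O(|C'|+w(C')+k)$, since each summand has weight more than $k$. A vertex lies in the smaller side at most $\log_2V$ times per stage. Each stage $i\ge1$ therefore costs $O(V\log V)$. Stage $0$ costs $O(Vk\log V)$.

Each edge of $K_{a+1}$ lies in one multigraph $H_{a,i}$ and moves $O(\log V)$ times. The level has at most $(\ell+1)V$ splits. It thus makes $O(V\log V)$ calls to ALG, apart from the query that ends each deletion.

*Totals.* The levels together use $O(VkL)=O(\Delta)$ words and calls, and $O(\Delta\log V)$ further time. Searching $G_{L+1}$ and scanning $G_L$ at smaller sides costs $O(Vk\log V)$. The copies of ALG for $G_{L+1}$ and for queries receive $O(\Delta)$ updates.

An updated edge lies in $O(1)$ levels in expectation, and costs $O(\log V)$ in each for hashing, sketch updates and dictionaries. Changing $L$ handles $O(Vk)$ edges at $O(\log V)$ each. Consecutive phases have comparable lengths, so an unfinished last phase can be charged to its predecessor or to initialization. ∎

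## C Lower Bound Proofs

*Proof of Lemma 8.* We bound both quantities on average over $v$, by $N^{-0.28}$ and $4S/n$ respectively. Markov's inequality then gives a row satisfying both claims.

*Part 1.* Let $\Omega$ consist of $T\ominus R$ and the colors $\sigma_u$ of all rows with no "?" in $T\ominus R$. Given $\Omega$, the vector $\sigma$ is determined by:

- the erased column colors;
- the entries of live blocks that point to $R$, with their positions, values, survival status and row colors;
- the list of wrongly answered queries.

Indeed, these recover $T$, and hence the color of every row with a surviving entry. Every other row has no "?" or has an entry in the second list. In bits,
$$H(\sigma\mid\Omega)\le\eta dN+O(\eta nd\log n)+O(nV^{-1/2}\log n)\le nN^{-0.28}.$$
By the chain rule, $\sum_vH(\sigma_v\mid\Omega,\sigma_{-v})\le H(\sigma\mid\Omega)$. The best predictor of a bit errs with probability at most its conditional entropy. When row $v$ has a surviving entry, $(\Omega,\sigma_{-v})$ is a function of $(T\ominus R,\sigma_{-v})$. This gives the predictor $g$ and the first bound.

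*Part 2.* Condition throughout on $(A,P,\xi)$. Let $O_u$ consist of $\rho_u$ and $X_{u,A}$ with its surviving entries masked. The rows are independent given $O=(O_u)_u$, so
$$\sum_vI(X_{v,A};M\mid O)\le S.$$
Let $Y^b$ be the entries of $Y=X_{v,A}$ with color $b$. With probability $1/4$ we have $(\sigma_v,q_v)=(b,1)$, and then $O_v$ reveals exactly $\chi$ and $Y^{1-b}$. Hence
$$I(X_{v,A};M\mid O)\ge\tfrac14\sum_{b}I(Y^b;M\mid Y^{1-b},\chi,O_{-v})\ge\tfrac14I(Y;M\mid\chi,O_{-v}).$$
The last step uses the independence of $Y^0$ and $Y^1$ given $\chi$. The final mutual information is $I(Y;M\mid\Gamma,\xi)$. ∎

*Proof of Lemma 9.* Write $J=J(\theta)$ and $D=\{(j,X_{v,j}):j\in J\}$. Let $T^b$ be the transcript with live blocks $A\cup J$ and coloring $P^b$, in which the other rows follow their types and row $v$ survives exactly on $J$. Both $T^b$ and $\sigma_{-v}$ are determined by
$$\Psi^b=(\theta,J,F^b,Y,\xi_{\bar A\setminus J}).$$
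Within live blocks, the two colorings differ only on $D$. Therefore
$$T^0\ominus(R\cup D)=T^1\ominus(R\cup D).\tag{3}$$
Let $\mathcal E^b(R')$ be the event that $J\ne\emptyset$ and $g(T^b\ominus R',\sigma_{-v})\ne b$. By (3), if $J\ne\emptyset$ then $\mathcal E^b(R\cup D)$ holds for some $b$.

*Comparison with the hard input.* Fix $\theta$ and put $q=e^{-\theta}$. Compare world $b$ with the hard input conditioned on $(\sigma_v,q_v)=(b,q)$. In both, the blocks independently take one of four states, according to liveness and the entry of row $v$.

| State | World $b$ | Hard input |
|---|---|---|
| block not live | $1/2-q/4$ | $1/2$ |
| live, entry of color $1-b$ | $1/4$ | $1/4$ |
| live, entry of color $b$, deleted | $1/4$ | $(1-q)/4$ |
| live, entry survives | $q/4$ | $q/4$ |

Given the states, the transcript and $\sigma_{-v}$ have the same law in both experiments. The $\chi^2$-divergence per block is at most $q^2$. So the likelihood ratio has second moment at most $e^{q^2d}\le e^\lambda$.

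The event $\{\sigma_v=b,\ q_v<1\}$ has probability $1/4$. Cauchy–Schwarz and Lemma 8 now give
$$\Pr[\mathcal E^b(R)]\le\big(12e^\lambda N^{-0.28}\big)^{1/2}=O(N^{-0.135}).\tag{4}$$

*Hiding $D$ in $R$.* Condition on $\Psi^b$. Let $\nu$ be the law of $D$, restricted without renormalization to outcomes with no heavy subset in world $b$. The clocks are independent of $X$, so conditioning on $J$ does not change the probabilities in the definition of heaviness. For every $D$ in the support of $\nu$ and every $D_0\subseteq D$, we thus have
$$\nu\{D':D_0\subseteq D'\}\le N^{-0.4|D_0|}.$$
Under $\nu$, the set $R\cup D$ has density $f(R')=\sum_{D\subseteq R'}\nu(D)\eta^{-|D|}$ with respect to the law of $R$. Its second moment is
$$\mathbb Ef(R)^2=\sum_{D,D'}\nu(D)\nu(D')\eta^{-|D\cap D'|}\le\sum_D\nu(D)\sum_{D_0\subseteq D}\big(N^{-0.4}/\eta\big)^{|D_0|}\le(1+N^{-0.1})^d\le2.$$
Apply Cauchy–Schwarz, average over $\Psi^b$, and use (4):
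$$\Pr[J\text{ is light and }\mathcal E^b(R\cup D)]\le\sqrt{2\Pr[\mathcal E^b(R)]}=O(N^{-0.0675}).$$
Summing over $b$ proves the lemma. ∎

*Proof of Lemma 10.* For distributions $\mu,\pi$ and $x>1$, we have
$$\mu\{\ln(\mu/\pi)>x\}\le D_{\mathrm{KL}}(\mu\Vert\pi)/(x-1).\tag{5}$$
This holds because the divergence is the sum of the nonnegative terms $\mu\ln(\mu/\pi)-\mu+\pi$.

Put $s=12\lambda\Lambda\ln N$, so that $I(Y;M\mid\Gamma,\xi)\le s$. Given $(\Gamma,\xi)$, the law $\pi$ of $Y$ is a product of uniform distributions on color classes. It depends only on $\Gamma$. All constants hidden below are absolute.

*Step 1: little is known about row $v$.* By (5), with probability at least $0.95$,
$$\Pr[Y\mid F,\xi]\le e^{20s+1}\pi(Y).\tag{6}$$
Call a block $j\notin A$ **exposed** if $\Pr[X_{v,j}\mid F,\xi_{-j}]>N^{-0.9}$. The set $A$ is uniform, and is independent of $X$ and the rest of $F$. Pairing $A$ with $A\cup\{j\}$ shows that the expected number of exposed blocks equals
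$$\mathbb E\,\big|\{j\in A:\Pr[X_{v,j}\mid F,\xi]>N^{-0.9}\}\big|.$$
Every color class in every block has at least $N/4$ columns, except with probability $e^{-\Omega(N)}$. Divergence from a product measure is at least the sum of the marginal divergences. So by (5), this expectation is at most $s/(0.09\ln N)+o(1)=O(\lambda\Lambda)$.

Thus, with probability at least $0.8$, both worlds satisfy (6) and have $O(\lambda\Lambda)$ exposed blocks. Given such an outcome, $J_0=J(2\Lambda)$ avoids all these blocks with probability at least
$$(1-e^{-2\Lambda})^{O(\lambda\Lambda)}=e^{-O(\lambda)}.$$

*Step 2: a reference distribution.* Fix $b$, $F^b$ and $J_0$, and let $\mu$ be the conditional law of $\xi$. A *line* is a set of values of $\xi$ obtained by fixing all blocks except one block of $J_0$.

Start from the set of $\xi$ for which no block of $J_0$ is exposed in world $b$. Whenever a line meets the current set in a positive fraction of its $\mu$-mass that is less than $N^{-0.1}$, delete that intersection. Call the final set $\mathcal C^b$. Each line is deleted at most once, so the total mass deleted is at most $dN^{-0.1}$. Under $\mu(\cdot\mid\mathcal C^b)$,
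$$\Pr[X_{v,j}=x\mid\xi_{-j}]\le N^{-0.8}\qquad\text{for all }j\in J_0,\ x\in[N].\tag{7}$$

Let $\mathcal G$ be the event that both worlds satisfy (6) and $\xi\in\mathcal C^0\cap\mathcal C^1$. For small $\varepsilon$,
$$\Pr[\mathcal G]\ge e^{-O(\lambda)}-2dN^{-0.1}=e^{-O(\lambda)}.$$
Given $F^b$ and the clocks, the law of $(\xi,Y)$ restricted to $\mathcal G$ is at most $e^{20s+1}$ times the **reference law** $\mu(\cdot\mid\mathcal C^b)\times\pi$.

*Step 3: few removals are forced.* Start at time $2\Lambda$ with $J^*=J_0$. A member $j$ of $J^*$ leaves when its clock rings at time $\tau_j$. At the start and after each ring, repeatedly **force** a heavy subset out of $J^*$ until $J^*$ is light, choosing the subset by a fixed rule. Let $h$ be the total number of forced blocks.

The *script* of a run lists the forced blocks in order. With each block it records the number of earlier rings, the world in which its subset was heavy, and whether it begins a new subset. There are at most $(4d(d+1))^h\le N^{0.03h}$ scripts of length $h$.

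Fix a script, and let $b$ be a world responsible for at least $h/2$ of its blocks. Fix $F^b$ and the clocks. The script then determines the successive sets $J^*$.

Consider a step that forces $W$ in world $b$. The values of $Y$ and $\xi_{\bar A\setminus J^*}$ determine whether the earlier world-$b$ subsets were heavy. They also determine a list of at most $N^{0.4|W|}$ values of $X_{v,W}$ for which $W$ is heavy. Under the reference law, (7) and the chain rule give each value conditional probability at most $N^{-0.8|W|}$.

So all world-$b$ subsets of the script are heavy with reference probability at most $N^{-0.2h}$. With $h_0=10(20s+1)/\ln N+10=O(\lambda\Lambda)$, we obtain
$$\Pr[\mathcal G\text{ and }h\ge h_0]\le e^{20s+1}\sum_{h\ge h_0}N^{-0.17h}\le1/N.$$
Hence $\Pr[h<h_0]\ge e^{-O(\lambda)}$.

*Step 4: the clocks can imitate the forced removals.* Condition on everything except the clocks, and on the whole trajectory of $J^*$. If block $j$ was forced at time $\theta_j$, all that is known about its clock is that $\tau_j>\theta_j$. The residual times $\tau_j-\theta_j$ are therefore independent exponentials.

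We have $J(\theta)=J^*(\theta)$ exactly when every block forced by time $\theta$ has also rung by time $\theta$. By Jensen's inequality, this has conditional probability
$$\frac1\Lambda\int_{2\Lambda}^{3\Lambda}\prod_{j:\ \theta_j\le\theta}\big(1-e^{-(\theta-\theta_j)}\big)\,d\theta\ \ge\ \exp\Big(\frac h\Lambda\int_0^\infty\ln(1-e^{-x})\,dx\Big)\ \ge\ e^{-2h/\Lambda}.$$
The set $J^*(\theta)$ is always light. Therefore $J(\theta)$ is light with probability at least $\Pr[h<h_0]\,e^{-2h_0/\Lambda}=e^{-O(\lambda)}$. ∎
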